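\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{An isomorphism theorem for free point processes\\ and free Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\begin{quotation}
We prove a free counterpart of Ornstein's isomorphism theorem. Every nonzero stationary free Poisson random measure on $\R^d$, with arbitrary intensity and marks, generates the same dynamical system as free white noise. In particular, the free extremal processes of the three types and free Brownian motion are invertible stationary codings of one another. In discrete time, all non-degenerate free identically distributed families indexed by a given countably infinite group are isomorphic. Thus no analogue of entropy distinguishes them.
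\end{quotation}

\section{Introduction}

A classical i.i.d.\ sequence gives rise to two basic limit objects. Brownian motion describes its sums, and the Poisson random measure describes its extreme values. Their sample paths are very different, but Ornstein's theory shows that they define the same dynamical system: each can be recovered from the other by a map which commutes with time shifts (\cite{ornstein74}, \cite{ow87}). The i.i.d.\ sequences themselves are not all isomorphic. They are classified by their entropy (\cite{ornstein70}). In this paper we solve the corresponding isomorphism problems in free probability.

Let $X_i$ be free self-adjoint variables with a common distribution $\mu$. Ben Arous and Voiculescu \cite{bav06} found the three possible types of limit laws of their maximum in the spectral order. Ben Arous and Kargin \cite{bak09} introduced the free point process of the normalized sample. They related the convergence of the maximum to the convergence of this process to a free Poisson random measure (\cite{voiculescu98}, \cite{bnt05}), whose intensity $\lambda(dx)$ is the same as in the classical case. If the time of each observation is recorded, the free point process becomes
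\begin{equation*}
f\mapsto \sum_{i\in\mathbb{Z}} f\left(\frac{i}{n},\frac{X_i-b_n}{a_n}\right),
\end{equation*}
and the limit object is the stationary free Poisson random measure with intensity $dt\,\lambda(dx)$. Measures of this form, together with free Brownian motion, are also the ingredients of the free L\'evy--It\^o decomposition \cite{bnt05}. We ask how much of $\mu$ or $\lambda$, and of the difference between sums and extremes, is remembered by the dynamics.

Throughout, $G$ is either $\R^d$ or a countably infinite group, equipped with Lebesgue or counting measure. We write $f_g(t)=f(g^{-1}t)$.

\begin{definition}
A \emph{system} is a von Neumann algebra with separable predual and a faithful normal tracial state $\tau$, together with a continuous trace-preserving action $\sigma$ of $G$. Two systems are \emph{conjugate}, written $\cN\cong\cM$, if there is a trace-preserving isomorphism between them which intertwines the actions. The free product $\cN*\cM$ carries the diagonal action.
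\end{definition}

We consider three families of systems.

The \emph{free white noise} $\Gamma$ is generated by a semicircular family $S(f)$, indexed by real $f\in L^2(G)$, with $\tau(S(f)S(h))=\langle f,h\rangle$ and $\sigma_gS(f)=S(f_g)$. For $G=\R$ it is generated by the increments of free Brownian motion. The free product of $r$ copies of $\Gamma$ is denoted by $\Gamma_r$.

The \emph{free Poisson system} $\cP(\lambda)$ is generated by the free Poisson random measure with intensity $dt\,\lambda(dx)$ on $\R^d\times E$. Here $\lambda$ is a $\sigma$-finite measure on a standard Borel space $E$ of marks, and $\R^d$ acts by translations.

The \emph{free Bernoulli shift} $\cB(A)$, for countable $G$, is the free product of copies of a tracial von Neumann algebra $A$, indexed by $G$ and permuted by left translation. The sequence $X_i$ above generates $\cB(L^\infty(\mu))$.

\begin{theorem}
\label{thm_main}
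(i) Let $G=\R^d$. For every $\lambda\neq0$ and every $1\leq r\leq\infty$,
\begin{equation*}
\cP(\lambda)\cong\cP(\lambda)*\Gamma_r\cong\Gamma_r\cong\Gamma .
\end{equation*}
(ii) Let $G$ be countably infinite. Then $\cB(A)\cong\Gamma$ whenever $A\neq\mathbb{C}$ is hyperfinite or is a free group factor. In particular, the systems $\cB(L^\infty(\mu))$, where $\mu$ is not a point mass, are all conjugate.
\end{theorem}

In continuous time, then, the parallel between the classical and the free theory persists. In discrete time it breaks down. For example, fix a level $x$ with $0<\mu((x,\infty))<1$. The sequence of exceedances $1_{(x,\infty)}(X_i)$ is conjugate to the whole sequence $X_i$, however rare the exceedances are. In the classical case its entropy tends to zero as they become rare.

Theorem \ref{thm_main} follows from two absorption theorems which go in opposite directions. The first needs no hyperfiniteness.

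\begin{theorem}
\label{thm_absorb}
Let $\cN$ be $\Gamma$, or $\cP(\lambda)$ with $\lambda\neq0$, or $\cB(A)$ with $A\neq\mathbb{C}$. Then $\cN*\Gamma_\infty\cong\cN$.
\end{theorem}

\begin{theorem}
\label{thm_poisson}
Let $G=\R^d$. Then $\cP(\lambda)*\Gamma_\infty\cong\Gamma_\infty$ for every $\lambda$.
\end{theorem}

Let us compare these statements with earlier work. Without the action, the algebras in Theorem \ref{thm_main} are identified by the results of Dykema \cite{dykema93}; see Yang \cite{yang24} for free Poisson algebras. St{\o}rmer \cite{stormer92} showed that the Connes--St{\o}rmer entropy of the free shift vanishes. The crossed product of $\cB(A)$ is $A*L(G)$, so for $G=\mathbb{Z}$ the crossed product of $\Gamma_r$ is $L(\mathbb{F}_{r+1})$. This possible obstruction to conjugacy was removed by the recent OpenAI preprint \cite{openai26}, which shows that the free group factors are isomorphic. An isomorphism of crossed products does not by itself give a conjugacy. In the other direction, Theorem \ref{thm_absorb} gives
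\begin{equation*}
A*L(G)\simeq A*L(G)*L(\mathbb{F}_\infty)
\end{equation*}
for every $A\neq\mathbb{C}$ and every countably infinite $G$, and so it contains the isomorphism of the free group factors.

The general plan behind Theorem \ref{thm_absorb} is to move a free factor slightly, by trace-preserving flows, until it nearly contains an additional free variable, and then to pass to a limit. As we understand it, this is the plan of \cite{openai26}, and we claim no credit for it. No result of that paper is used. Trace-preserving polynomial flows go back to Voiculescu \cite{voiculescu02}, and our main estimate is a Stein kernel estimate in the spirit of \cite{knps12}. The new point is that a stationary flow can exchange a \emph{narrow frequency band} of white noise with a polynomial of high degree, with an error small enough to be summed over all bands.

Theorem \ref{thm_poisson} has a different proof. It combines a flip of the Poisson measure, similar to Popa's malleability \cite{popa06}, with sampling of band-limited functions at the critical density. The conjugacies are obtained as limits, and we do not claim that they respect the time filtrations.

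Section \ref{sec_prelim} collects the necessary tools. Section \ref{sec_1} deduces Theorem 1 from Theorems 2 and 3, which are proved in Sections \ref{sec_2} and \ref{sec_3}. An example at the end treats the free extremal processes.

\section{Preliminaries\label{sec_prelim}}

\subsection{Free independence}

Our reference for free probability is \cite{ns06}. We write $\|y\|_2=\tau(y^*y)^{1/2}$. Distances and limits refer to this norm unless we say otherwise. The trace-preserving conditional expectation onto $\cN$ is $E_{\cN}$.

\begin{lemma}
\label{lem_pairs}
Consider a product whose factors are taken from a family of free algebras.\newline
(i) If one of the algebras contributes exactly one factor, and this factor is centered, then the trace of the product is zero.\newline
(ii) Suppose that $n$ of the algebras contribute exactly two factors each, $x_i$ and $x_i'$, all centered. Then the absolute value of the trace is at most $\prod_{i}|\tau(x_ix_i')|$ times the product of the operator norms of the other factors.
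\end{lemma}

\textbf{Proof:} If $x,x'$ are centered and $\{x,x'\}$ is free from $\{a,b\}$, then
\begin{equation}
\tau(xa)=0,\qquad \tau(xax'b)=\tau(xx')\tau(a)\tau(b). \label{eq_pair}
\end{equation}
The first identity gives (i). The second gives (ii) by induction, because by (i) the trace vanishes if another pair is split between $a$ and $b$. QED.

\subsection{Free Poisson random measure}

Let $(\Theta,\nu)$ be a $\sigma$-finite measure space, and let $\mathcal{F}$ be the full Fock space over $L^2(\nu)$, with vacuum $\Omega$. Let $\ell(f)$ be the left creation operator. Let $p(f)$ multiply the first tensor factor by $f$ and annihilate $\Omega$. The integral of $f\in L^1\cap L^\infty$ against the free Poisson random measure with intensity $\nu$ is realized as
\begin{equation}
M(f)=\int f\,d\nu+M^\circ(f),\qquad M^\circ(f)=\ell(f)+\ell(\bar f)^*+p(f). \label{eq_fock}
\end{equation}
The vacuum state is a faithful trace on the generated von Neumann algebra, and $\|M^\circ(f)\|_2=\|f\|_2$. The free cumulant of $M(f_1),\ldots,M(f_n)$ is $\int f_1\cdots f_n\,d\nu$. We denote the free Poisson law with intensity $a$ by $\mathrm{MP}_a$. The law $\mathrm{MP}_1$ has no atoms.

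We use three standard facts (\cite{ns06}, Lectures 12, 14 and 15).

(F1) If $\nu$ is a probability measure and $b$ is a quarter-circular variable free from $L^\infty(\nu)$, then $f\mapsto bfb$ is a free Poisson random measure with intensity $\nu$.

(F2) If $q$ is a projection of trace $a>0$, free from $M$, then $a^{-1}qM(\cdot)q$ is a free Poisson random measure with intensity $\nu/a$ in the corner cut by $q$, with its normalized trace.

(F3) The polar decomposition of a circular variable consists of a Haar unitary and a quarter-circular variable, and these are free.

\subsection{A criterion for conjugacy}

An automorphism of a system always preserves $\tau$ and commutes with $\sigma$. The next lemma is the familiar approximate intertwining argument.

\begin{lemma}
\label{lem_criterion}
Let $\cN$ be an invariant subalgebra of a system $\cM$. Suppose that $\beta_n$ are automorphisms of $\cM$ such that $\beta_ny\to y$ for all $y\in\cN$, and $\dist(\beta_nz,\cN)\to0$ for all $z$ in a generating subset of $\cM$. Then $\cN\cong\cM$.
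\end{lemma}

\textbf{Proof:} The elements $z$ with $\|\beta_nz-E_{\cN}\beta_nz\|_2\to0$ form a von Neumann subalgebra, so all $z\in\cM$ have this property. Take dense sequences $y_j\in\cN$ and $z_j\in\cM$, and let $\theta_0$ be the identity. We define inductively $\theta_i=\theta_{i-1}\beta_n^{-1}$ and elements $y_{i,j}\in\cN$, $j\leq i$. If $n$ is large enough, we can arrange that
\begin{equation*}
\|z_j-\theta_iy_{i,j}\|_2<2^{-i}\quad(j\leq i),\qquad \|\theta_iy-\theta_{i-1}y\|_2<2^{-i},
\end{equation*}
where $y$ runs over $y_1,\ldots,y_i$ and all $y_{i',j}$ with $i'<i$. Then $\theta_i$ converges pointwise on $\cN$ to a trace-preserving equivariant $*$-homomorphism $\theta$. Its range is a von Neumann subalgebra and $\|z_j-\theta y_{i,j}\|_2\leq2^{1-i}$, so $\theta$ is onto. QED.

\section{Proof of Theorem 1\label{sec_1}}

Theorem \ref{thm_absorb} with $\cN=\Gamma$ gives $\Gamma\cong\Gamma_\infty$. Taking free products, we get $\Gamma_r\cong\Gamma_\infty$ for $1\leq r\leq\infty$. For $G=\R^d$ and $\lambda\neq0$, Theorems \ref{thm_absorb} and \ref{thm_poisson} give
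\begin{equation*}
\cP(\lambda)\cong\cP(\lambda)*\Gamma_\infty\cong\Gamma_\infty ,
\end{equation*}
and (i) follows.

For countable $G$ we have $\Gamma_\infty=\cB(L(\mathbb{F}_\infty))$. Hence Theorem \ref{thm_absorb} says that $\cB(A)\cong\cB(A*L(\mathbb{F}_\infty))$. If $A\neq\mathbb{C}$ is hyperfinite, then $A*L(\mathbb{Z})$ is an interpolated free group factor $L(\mathbb{F}_s)$ by \cite{dykema93}. Also $L(\mathbb{F}_s)*L(\mathbb{F}_\infty)\simeq L(\mathbb{F}_\infty)$ by \cite{dykema94}. Therefore $\cB(A)\cong\Gamma_\infty\cong\Gamma$ for every $A$ in (ii). QED.

\section{Proof of Theorem 2\label{sec_2}}

If $\cN$ absorbs $\Gamma_\infty$, then so does every free product $\cN*\cN'$. In the Poisson case we may therefore assume that $\lambda$ is finite. In this section $C$ denotes constants that depend only on $\cN$ and on the variable $x$ fixed below.

\subsection{Local derivations}

We regard $\mathcal{A}\otimes\mathcal{A}$ as a bimodule over an algebra $\mathcal{A}$ by outer multiplication, and we write $(a\otimes b)\#z=azb$. As in \cite{voiculescu98b}, a derivation $D:\mathcal{A}\to\mathcal{A}\otimes\mathcal{A}$ has \emph{conjugate variable} $\psi\in\mathcal{A}$ if
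\begin{equation}
(\tau\otimes\tau)(Dy)=\tau(\psi y),\qquad y\in\mathcal{A}. \label{eq_conj}
\end{equation}

\begin{lemma}
\label{lem_conj}
Let $\mathcal{A}$ and $\mathcal{A}'$ be free unital $*$-algebras, and let $D$ be a derivation of $\mathcal{A}$ with conjugate variable $\psi$. Extend $D$ to the algebraic free product by $D\mathcal{A}'=0$.\newline
(i) The extension has conjugate variable $\psi$.\newline
(ii) If $D'$ is a derivation of $\mathcal{A}'$ with conjugate variable $\psi'$, extended in the same way, then $\tau(Dy\#\psi')=\tau(D'y\#\psi)$ for every $y$ in the algebraic free product.
\end{lemma}

\textbf{Proof:} By freeness, both sides of (\ref{eq_conj}) vanish on $\mathcal{A}'$ and on alternating products of two or more centered elements. This proves (i).

For (ii), let $y$ be a product of elements of $\mathcal{A}$ and $\mathcal{A}'$, arranged on a circle. Use traciality and then (i) for $D'$. This expresses $\tau(Dy\#\psi')$ as the sum over all ways to cut the circle once by $D$ and once by $D'$, where each term is the product of the traces of the two arcs. The same computation expresses $\tau(D'y\#\psi)$ as the same sum. QED.

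Put $U=V=\{e\}$ if $G$ is countable, and $U=[0,1]^d$, $V=[-1,1]^d$ if $G=\R^d$. In each of our three cases we specify \emph{letters at} $g\in G$, which always include $1$. The letters generate a weakly dense $*$-algebra $\cN_0$. We also specify a self-adjoint $x\in\cN_0$ with $\tau(x)=0$ and $\tau(x^2)=1$, and a derivation $\partial$ of $\cN_0$ with conjugate variable $x$.

\emph{Bernoulli shift.} The letters at $g$ are the contractions in the $g$-th copy of $A$. Take $x$ in the copy at $e$. Let $\partial$ vanish on the other copies, and on this copy put
\begin{equation*}
\partial a=\tfrac12\,(ax\otimes1-a\otimes x-x\otimes a+1\otimes xa).
\end{equation*}
This is half the commutator of $a$ with $x\otimes1-1\otimes x$. Identity (\ref{eq_conj}) is clear on the copy at $e$, and Lemma \ref{lem_conj}(i) extends it to $\cN_0$.

\emph{White noise.} The letters at $g$ are the variables $S(f)$, where $f$ is real, continuous, supported in $gU$, and $|f|\leq1$. Take a continuous $\chi\geq0$ supported in $U$ with $\|\chi\|_2=1$. Put $x=S(\chi)$ and $\partial S(f)=\langle f,\chi\rangle1\otimes1$. Then (\ref{eq_conj}) is the free Wick formula.

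\emph{Poisson system.} The letters at $g$ are the variables $M(f)$, where $f$ is real, continuous as a map from $\R^d$ to $L^\infty(\lambda)$, supported in $gU$, and $|f|\leq1$. Take $\chi$ as before, rescaled so that $x=M^\circ(\chi)$ has variance one, and put
\begin{equation*}
\partial M(f)=\tfrac12\,(M(\chi f)\otimes1+1\otimes M(\chi f)).
\end{equation*}
Expand $\tau(xM(f_1)\cdots M(f_n))$ in free cumulants, and group the partitions according to the first index $j$ in the block of $x$. The result is
\begin{equation*}
\sum_j\tau\big(M(f_1)\cdots M(f_{j-1})\big)\,\tau\big(M(\chi f_j)M(f_{j+1})\cdots M(f_n)\big).
\end{equation*}
Grouping according to the last index gives the mirror formula. The average of the two is (\ref{eq_conj}).

In the last two cases $\partial$ is well defined, because the Fock representation shows that $\cN_0$ is the tensor algebra over the test functions.

Let $x_h$ and $\partial_h$ be the translates of $x$ and $\partial$ by $h\in G$. The three cases have the following properties in common. The letters are uniformly bounded, and variables located in disjoint subsets of $G$ are free. We have $(\partial_hy\#z)^*=\partial_h(y^*)\#z^*$. If $y$ is a letter at $g$, then $\partial_hy$ vanishes unless $h\in gV$, and it is a linear combination, with coefficients bounded by $C$, of at most four tensors of letters at $g$.

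Put
\begin{equation*}
\rho(g)=\tau(xx_g),\qquad\gamma_m=\int_G\rho^m,\qquad\kappa_m=\rho^m/\gamma_m .
\end{equation*}
For countable $G$, $\rho$ is the indicator of $e$. For $G=\R^d$, it is continuous, even and supported in $V$, and $0\leq\rho(g)<1=\rho(0)$ for $g\neq0$. Hence $\kappa_m$ is an approximate identity. The inequality $\gamma_m^2\leq\gamma_{m-1}\gamma_{m+1}$ shows that $\gamma_{m+1}/\gamma_m$ is non-decreasing. Therefore
\begin{equation}
\gamma_{m-1}\leq\gamma_{m-2}\leq C\gamma_m,\qquad m\geq3. \label{eq_gamma}
\end{equation}

\subsection{Construction of the flows}

We work in $\cN*\Gamma$, and from now on $S$ denotes the white noise of the second factor. Fix a real nonzero $k\in C_c(G)$ with $k(g^{-1})=k(g)$, and let $F$ be its support. Fix also integers $m\geq7$ and $L\geq1$.

We choose $mL$ widely separated points $g_a\in G$. If $G$ is countable, we choose them one at a time so that
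\begin{equation*}
g_a\notin W_{<a}W_{<a}^{-1}W_{<a}\cup F^{-1}FW_{<a},\qquad W_{<a}=\{g_1,\ldots,g_{a-1}\},
\end{equation*}
and we call the points of $G$ \emph{cells}. If $G=\R^d$, we put $g_a=(3^a\Lambda,0,\ldots,0)$, where $\Lambda$ is so large that $V$ and $F+V$ lie in $[-\Lambda/8,\Lambda/8]^d$. The cells are then the cubes of side $\Lambda$ centered at the points of $\Lambda\mathbb{Z}^d$.

In both cases, for $g\neq e$ there are at most two pairs $(a,b)$ with $gg_a=g_b$. Indeed, let $a_0$ be the largest index that occurs in these pairs. If some pair did not contain $a_0$, we would get $g_{a_0}\in W_{<a_0}W_{<a_0}^{-1}W_{<a_0}$.

Divide the points into $L$ ordered sets $W_1,\ldots,W_L$ of size $m$. A \emph{configuration} is a pair $P=(t,l)$ with $t\in G$ and $l\leq L$. Its points $p_1,\ldots,p_m$ are those of $tW_l$. We write $\int dP$ for $\sum_l\int dt$. When $G=\R^d$, every configuration that contributes to the estimates below has $t\in\Lambda\mathbb{Z}^d+[-\Lambda/8,\Lambda/8]^d$, so each $x_{p_j}$ is located inside one cell. Write $P\sim P'$ if $P$ and $P'$ occupy the same cells. This forces $l=l'$, and also $t=t'$ if $G$ is countable. Our choices have two consequences.

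(C1) Inequivalent configurations share at most two cells.

(C2) Inequivalent configurations $(t,l)$ and $(t',l')$ with $t,t'\in F$ share no cell.

Let $w_P=x_{p_1}\cdots x_{p_m}$, and for each $j$ write $w_P=a_jx_{p_j}b_j$. With $c=(2L\gamma_m)^{-1/2}$, define
\begin{equation*}
\phi_P=c\,(w_P+w_P^*),\qquad D_Py=\frac cm\sum_{j=1}^m\partial_{p_j}y\#(b_j\otimes a_j+a_j^*\otimes b_j^*).
\end{equation*}
Since $\partial_{p_j}$ annihilates $a_j$ and $b_j$,
\begin{equation*}
(\tau\otimes\tau)\big(\partial_{p_j}y\#(b_j\otimes a_j)\big)=(\tau\otimes\tau)\,\partial_{p_j}(b_jya_j)=\tau(x_{p_j}b_jya_j)=\tau(w_Py).
\end{equation*}
The same computation applies to $w_P^*$. Thus $D_P$ is a derivation with conjugate variable $\phi_P$. Put $s_P=S(k_t)$ and $\phi(h)=\int h(t)\phi_P\,dP$. We define a derivation $\delta$, with values in $\cN*\Gamma$, by
\begin{equation}
\delta y=\int D_Qy\#s_Q\,dQ\quad(y\in\cN_0),\qquad\delta S(h)=-\phi(h*k)\quad(h\in C_c(G)). \label{eq_delta}
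\end{equation}
The integrands are norm continuous and compactly supported. The derivation commutes with taking adjoints and with the action of $G$.

\begin{proposition}
\label{prop_flow}
We have $\tau\circ\delta=0$. There is a one-parameter group $\beta_u$ of automorphisms of $\cN*\Gamma$ such that $\frac{d}{du}\beta_uz=\beta_u\delta z$ whenever $z$ is a letter, or $z=S(h)$ or $\phi(h)$ with $h\in C_c(G)$.
\end{proposition}

\textbf{Proof:} For $Q=(t,l)$, the derivation $D'_QS(h)=\langle h,k_t\rangle1\otimes1$ has conjugate variable $s_Q$, and $\langle h,k_t\rangle=(h*k)(t)$. Hence
\begin{equation*}
\delta z=\int\big(D_Qz\#s_Q-D_Q'z\#\phi_Q\big)\,dQ ,
\end{equation*}
and $\tau(\delta z)=0$ by Lemma \ref{lem_conj}(ii).

A \emph{word} is a product of letters of $\cN$ and of $\Gamma$. Let $\cM_0$ be the $*$-algebra spanned by the integrals of compact continuous families of words against finite complex measures. We extend $\delta$ to $\cM_0$ by applying it under the integral sign. The identity $\tau(\delta(z)z')=-\tau(z\,\delta z')$ shows that this extension is well defined.

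By locality there are constants $K$ and $N$ such that, for each letter $y$, the element $\delta y$ is an integral of words of length at most $N$ against a measure of total variation at most $K$. Let $B\geq1$ bound the norms of the letters. For a word $w$ of length $n$, the Leibniz rule gives
\begin{equation*}
\|\delta^jw\|\leq B^{n+jN}K^j\prod_{i=0}^{j-1}(n+iN).
\end{equation*}
So $\beta_uz=\sum_ju^j\delta^jz/j!$ converges in operator norm for all $z\in\cM_0$ and $|u|<u_0=(NKB^N)^{-1}$. It defines a trace-preserving equivariant $*$-homomorphism on $\cM_0$, which therefore extends to $\cN*\Gamma$. Rearranging the series gives $\beta_u\beta_v=\beta_{u+v}$ for $|u|+|v|<u_0$. Hence these maps are invertible and extend to a one-parameter group. The differential equation follows from the series at $u=0$ and the group law. QED.

\subsection{The main estimate}

\begin{proposition}
\label{prop_estimate}
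If $L$ is large enough, depending on $m$ and $k$, then\newline
(i) $\langle\phi(h),\phi(h')\rangle=\langle h*\kappa_m,h'\rangle$, and in particular $\|\phi(h)\|_2\leq\|h\|_2$;\newline
(ii) $\|\delta y\|_2\leq C\|k\|_2/\sqrt m$ for every letter $y$ of $\cN$;\newline
(iii) $\|\delta\phi(k)-S(k*\kappa_m*k)\|_2\leq C\|k\|_2^2$.
\end{proposition}

\textbf{Proof:} (i) By stationarity, take $P=(e,l)$ and $P'=(t,l')$. By (C1) and Lemma \ref{lem_pairs}(i), $\tau(\phi_P\phi_{P'})=0$ unless $l=l'$ and $t\in V$. In that case (\ref{eq_pair}) gives $\tau(w_Pw_{P'}^*)=\rho(t)^m$ and $\tau(w_Pw_{P'})=0$. The sum over $l$ and $l'$ is $2Lc^2\rho(t)^m=\kappa_m(t)$.

(ii) We may assume that $y$ is a letter at $e$. The configurations $Q=(g,l)$ with $D_Qy\neq0$ form a set of measure at most $CLm$. For each of them, $D_Qy\#s_Q$ is $c/m$ times a sum of at most $C$ products. Each product contains one centered factor $x_p$ in each of the $m-1$ cells of $Q$ other than the cell of $y$. Its other factors are $s_Q$, which has norm $2\|k\|_2$, and two bounded factors in the cell of $y$.

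By (C1) and Lemma \ref{lem_pairs}, the terms for $Q$ and $Q'=(g',l')$ are orthogonal unless $Q\sim Q'$. In that case their inner product is at most $Cc^2m^{-2}\|k\|_2^2\,\rho(g^{-1}g')^{m-1}$ in absolute value. Using (\ref{eq_gamma}), we obtain
\begin{equation*}
\|\delta y\|_2^2\leq C\,\frac{c^2}{m^2}\,\|k\|_2^2\,Lm\,\gamma_{m-1}\leq\frac{C\|k\|_2^2}{m}.
\end{equation*}

(iii) Write $P=(t,l)$, and let $g$ be the translation parameter of $Q$. Then
\begin{equation*}
\delta\phi(k)=\iint k(t)R(P,Q)\,dP\,dQ,\qquad R(P,Q)=D_Q\phi_P\#s_Q .
\end{equation*}
For $a,b\in\cN$ we have $E_\Gamma(aS(h)b)=\tau(a)\tau(b)S(h)$. So $E_\Gamma\delta\phi(k)$ is linear in $S$. By Proposition \ref{prop_flow} and (i),
\begin{equation*}
\langle\delta\phi(k),S(h)\rangle=\langle\phi(k),\phi(h*k)\rangle=\langle k*\kappa_m*k,h\rangle .
\end{equation*}
Thus $E_\Gamma\delta\phi(k)=S(k*\kappa_m*k)$, and we must bound $(1-E_\Gamma)\delta\phi(k)$. Split the integral as $\sum_lR_l+R'$, where $R_l$ collects the pairs $P\sim Q$ with index $l$, and $R'$ collects the pairs $P\not\sim Q$.

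Each $R_l$ carries the factor $c^2$, so $\|R_l\|_2\leq C_{m,k}/L$ with $C_{m,k}$ independent of $L$. By (C2), $R_l\in\cN_l*\Gamma$ for some mutually free subalgebras $\cN_l\subset\cN$. Hence the elements $(1-E_\Gamma)R_l$ are orthogonal. Their sum has norm at most $C_{m,k}/\sqrt L$, which is less than $\|k\|_2^2$ for large $L$.

Now let $P\not\sim Q$. By (C1), $R(P,Q)$ is $c^2/m$ times a sum of at most $C$ products. Each product has exactly one centered factor $x_p$ in every cell that belongs to just one of $P$ and $Q$. Its other factors are $s_Q$ and at most four bounded factors in the shared cells.

Suppose that two such terms $R(P,Q)$ and $R(P',Q')$, with $t,t'\in F$, are not orthogonal. If one of the four configurations were inequivalent to all three others, it would have at least $m-6\geq1$ cells of its own, contrary to Lemma \ref{lem_pairs}(i). So either $P\sim P'$ and $Q\sim Q'$, or $P\sim Q'$ and $Q\sim P'$. In the second case $P$ and $P'$ are inequivalent and share a cell, which (C2) forbids. In the first case Lemma \ref{lem_pairs}(ii) gives
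\begin{equation*}
|\langle R(P,Q),R(P',Q')\rangle|\leq C\,\frac{c^4}{m^2}\,\|k\|_2^2\,\rho(t^{-1}t')^{m-2}\rho(g^{-1}g')^{m-2}.
\end{equation*}
For fixed $P$, the configurations $Q$ with $R(P,Q)\neq0$ have measure at most $CLm^2$. The integral over $g'$ contributes $\gamma_{m-2}$. Moreover,
\begin{equation*}
\iint|k(t)k(t')|\,\rho(t^{-1}t')^{m-2}\,dt\,dt'\leq\gamma_{m-2}\|k\|_2^2 .
\end{equation*}
Summing over the $L$ values of $l$ and using (\ref{eq_gamma}), we conclude that
\begin{equation*}
\|R'\|_2^2\leq C\,\frac{c^4}{m^2}\,L^2m^2\,\gamma_{m-2}^2\,\|k\|_2^4\leq C\|k\|_2^4 .
\end{equation*}
QED.

\subsection{Absorption of white noise, one band at a time}

Call a real function $q\in L^2(G)$ a \emph{band} if left convolution by $q$ is an orthogonal projection.

\begin{proposition}
\label{prop_band}
For every band $q$ there are automorphisms $\alpha_n$ of $\cN*\Gamma$ such that $\alpha_ny\to y$ for $y\in\cN$, $\alpha_nS(h)\to S(h)$ whenever $h*q=0$, and
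\begin{equation*}
\limsup_n\,\dist(\alpha_nS(q),\cN)\leq C\|q\|_2^2 .
\end{equation*}
\end{proposition}

\textbf{Proof:} Choose real symmetric $k_n\in C_c(G)$ which converge to $q$ in $L^2$ and whose convolution operators are contractions. For countable $G$ they exist by Kaplansky's density theorem. For $\R^d$, multiply $q$ by $\prod_j(1-|t_j|/n)_+$. Then $h*k_n\to h*q$ for every $h\in L^2(G)$. Choose $m_n\to\infty$ with $\|k_n*\kappa_{m_n}-k_n\|_2\to0$. Let $\alpha_n$ be the map $\beta_{\pi/2}$ constructed from $k=k_n$ and $m=m_n$, with $L$ as in Proposition \ref{prop_estimate}.

Since $\beta_u$ is an isometry of $L^2$, we have $\|\alpha_nz-z\|_2\leq\frac\pi2\|\delta z\|_2$. Part (ii) of Proposition \ref{prop_estimate} gives $\alpha_ny\to y$ for letters, and hence for all $y\in\cN$. Part (i) gives $\|\alpha_nS(h)-S(h)\|_2\leq\frac\pi2\|h*k_n\|_2$, first for $h\in C_c(G)$ and then for all $h$. This proves the second claim.

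Finally, let $z=S(k)+i\phi(k)$. By (\ref{eq_delta}) and parts (i) and (iii),
\begin{equation*}
\|\delta z-iz\|_2\leq\|k*k-k\|_2+\|k*\kappa_m*k-k\|_2+C\|k\|_2^2=C\|q\|_2^2+o(1).
\end{equation*}
Differentiating $e^{-iu}\beta_uz$, we find $\|\alpha_nz-iz\|_2\leq\frac\pi2\|\delta z-iz\|_2$. The self-adjoint part of $\alpha_nz-iz$ is $\alpha_nS(k)+\phi(k)$, and $\phi(k)\in\cN$. QED.

We can now finish the proof of Theorem \ref{thm_absorb}. If $G$ is countable, let $q$ be the indicator of $e$. If $G=\R^d$, let $\hat q$ be the indicator of a large ball centered at the origin. For every $\varepsilon>0$ we can write $q=q_1+\cdots+q_r$, where the $q_i$ are nonzero bands, $q_i*q_j=0$ for $i\neq j$, and $\|q_i\|_2\leq\varepsilon$.

For $\R^d$ it is enough to cut the ball into thin shells. For countable $G$, the number $\|q_i\|_2^2$ is the trace of $q_i$ in $L(G)$, so it is enough to see that no real projection in $L(G)$ is minimal among real projections. The real corner of such a projection would be a normed division algebra, and hence finite-dimensional. This is impossible, because $L(G)$ is diffuse for infinite $G$.

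Let $\beta=\alpha^{(r)}\cdots\alpha^{(1)}$, where $\alpha^{(i)}$ is given by Proposition \ref{prop_band} for $q_i$. We choose these automorphisms in the order $i=1,\ldots,r$. The map $\alpha^{(i)}$ takes $S(q_i)$ to within $2C\|q_i\|_2^2$ of some $y_i\in\cN$. It moves as little as we wish the variables $S(q_j)$ with $j\neq i$, the elements $y_1,\ldots,y_{i-1}$, and a prescribed finite subset of $\cN$. Thus $\beta$ is arbitrarily close to the identity on that subset, and the linear contraction
\begin{equation*}
Th=(1-E_{\cN})\beta S(h)
\end{equation*}
satisfies $\|Tq_i\|_2\leq3C\|q_i\|_2^2$.

The map $T$ is equivariant. Hence $T^*T$ commutes with left translations, and therefore with left convolution by each $q_i$. Since $q_i*q_j=\delta_{ij}q_j$, the vectors $Tq_i$ are orthogonal. Consequently
\begin{equation*}
\|Tq\|_2^2=\sum_i\|Tq_i\|_2^2\leq9C^2\varepsilon^2\|q\|_2^2 .
\end{equation*}
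For $h\in C_c(G)$, equivariance also gives
\begin{equation*}
\|Th\|_2\leq\|h-h*q\|_2+\|h\|_1\|Tq\|_2 .
\end{equation*}
Choosing first $q$ and then $\varepsilon$, we make this arbitrarily small for any given finite set of functions $h$.

In $\cN*\Gamma_\infty$, apply this construction successively to the first $n$ copies of $\Gamma$. At each step we keep the other copies fixed, and we nearly fix the elements of $\cN$ produced at the earlier steps. Letting $n$ grow, we obtain automorphisms that satisfy the hypotheses of Lemma \ref{lem_criterion} for $\cN\subset\cN*\Gamma_\infty$. This proves Theorem \ref{thm_absorb}. QED.

\section{Proof of Theorem 3\label{sec_3}}

Now $G=\R^d$, written additively. We construct automorphisms that take the Poisson variables close to quadratic expressions in white noise. Until the last step we assume that $\lambda_0=\lambda(E)$ is finite and positive, and we put $\cN=\cP(\lambda)*\Gamma$.

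\subsection{Circular variables indexed by a module}

A \emph{module} is a space $\cH=K\otimes L^2(\cN)$, where $K$ is a separable Hilbert space, together with a continuous unitary representation $U$ of $G$ such that $U_g(\xi y)=(U_g\xi)\sigma_g(y)$ for $y\in\cN$. The bounded right $\cN$-linear operators on $\cH$ form the algebra $B(K)\bar\otimes\cN$. Their $L^2$ norms are taken with respect to $\Tr\otimes\tau$. A \emph{morphism} is a bounded, right $\cN$-linear, equivariant map.

Let $\cR_1=L^2(G)\otimes L^2(\cN)$, with $(U_g\eta)(t)=\sigma_g(\eta(t-g))$. Let $\cR$ be the sum of countably many copies of $\cR_1$.

Take a basis of $K$ and corresponding circular variables $C_j$, which are $*$-free from each other and from $\cN$. Together with $\cN$ they generate an algebra $\cN\langle\cH\rangle$. For a bounded column $\xi=(\xi_j)$ over $\cN$, put $C(\xi)=\sum_jC_j\xi_j$. These variables form an $\cN$-valued circular family (see \cite{shlyakhtenko99}). That is, their joint moments with $\cN$ are sums over non-crossing pairings, computed from the covariances
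\begin{equation*}
E_{\cN}\big(C(\eta)^*yC(\xi)\big)=\tau(y)\,\eta^*\xi,\qquad E_{\cN}\big(C(\xi)yC(\eta)^*\big)=\tau(\eta^*\xi y).
\end{equation*}
It follows that $\sigma_gC(\xi)=C(U_g\xi)$ makes $\cN\langle\cH\rangle$ a system. It also follows that a unitary morphism $Z$ induces a conjugacy, which is the identity on $\cN$ and sends $C(\xi)$ to $C(Z\xi)$. Clearly,
\begin{equation*}
\cN\langle\cR\rangle=\cN*\Gamma_\infty,\qquad\cN\langle\cH\oplus\cR\rangle=\cN\langle\cH\rangle*\Gamma_\infty .
\end{equation*}

For a matrix $a=(a_{ij})$ over $\cN$ with $\|a\|_2<\infty$, define
\begin{equation*}
\mathcal{Q}(a)=\sum_{i,j}\big(C_ia_{ij}C_j^*-\delta_{ij}\tau(a_{ii})\big).
\end{equation*}
The summands are orthogonal and have norms $\|a_{ij}\|_2$, so $\mathcal{Q}$ is an isometry of $L^2$ spaces. We have $\mathcal{Q}(\xi\eta^*)=C(\xi)C(\eta)^*-\tau(\eta^*\xi)$. Hence $\sigma_g\mathcal{Q}(a)=\mathcal{Q}(U_gaU_g^*)$, and the conjugacy induced by $Z$ sends $\mathcal{Q}(a)$ to $\mathcal{Q}(ZaZ^*)$.

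\subsection{A flip of the Poisson measure}

Partition $\R^d\times E$ into sets $\Theta_j$ of measure one, and let $f^{j}$ be the restriction of $f$ to $\Theta_j$. By (F1) we can write
\begin{equation*}
M(f)=\sum_jb_jf^jb_j ,
\end{equation*}
where the quarter-circular variables $b_j$ and the algebras $L^\infty(\Theta_j)$ are all free. They belong to $\cP(\lambda)$, since $b_j=M(1_{\Theta_j})^{1/2}$ has trivial kernel.

From now on $\cH=\ell^2\otimes L^2(\cN)$. For $f\in L^2\cap L^\infty$, let $\xi(f)$ be the column $(f^jb_j)_j$. For $f\in L^\infty$, let $\pi(f)$ be the diagonal matrix with entries $f^j$. Then
\begin{equation*}
\xi(f)^*\xi(h)=M(\bar fh),\qquad\pi(f)\xi(h)=\xi(fh),\qquad\|\pi(f)\|_2=\|f\|_2 ,
\end{equation*}
and the vectors $\xi(f)y$ span a dense subspace of $\cH$. So the formula $U_g(\xi(f)y)=\xi(f_g)\sigma_g(y)$ makes $\cH$ a module, and $U_g\pi(f)U_g^*=\pi(f_g)$.

\begin{proposition}
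\label{prop_flip}
For every isometric morphism $J:\cH\to\cR$ there is an automorphism of $\cN\langle\cR\rangle$ which sends $M^\circ(f)$ to $\mathcal{Q}(J\pi(f)J^*)$ for all $f\in L^2\cap L^\infty$.
\end{proposition}

\textbf{Proof:} In $\cN\langle\cH\rangle$, take the polar decompositions $C_j^*=v_jb_j'$. By (F3) there is a trace-preserving $*$-automorphism $\theta$ of this algebra which fixes $\Gamma$ and acts by
\begin{equation*}
b_j\leftrightarrow b_j',\qquad v_j\mapsto v_j^*,\qquad f^j\mapsto v_j^*f^jv_j .
\end{equation*}
Direct substitution gives
\begin{equation*}
\theta M^\circ(f)=\mathcal{Q}(\pi(f)),\qquad\theta C(\xi(f))=C(\xi(\bar f))^* .
\end{equation*}
The variables $M^\circ(f)$ and $C(\xi(f))$, together with $\Gamma$, generate the algebra. On each of the four expressions $\sigma_g$ acts by translating $f$. Hence $\theta$ is equivariant, although the partition was not. Extend it by the identity to $\cN\langle\cH\oplus\cR\oplus\cR\oplus\cdots\rangle=\cN\langle\cH\rangle*\Gamma_\infty$.

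Put $e=JJ^*$. The map
\begin{equation*}
(\eta,r_1,r_2,\ldots)\mapsto\big(J\eta+(1-e)r_1,\ er_1+(1-e)r_2,\ er_2+(1-e)r_3,\ \ldots\big)
\end{equation*}
is a unitary morphism from $\cH\oplus\cR\oplus\cR\oplus\cdots$ onto $\cR\oplus\cR\oplus\cdots$ which extends $J$. Let $\Psi$ be the induced conjugacy. Then $\Psi\theta\Psi^{-1}$ sends $M^\circ(f)$ to $\mathcal{Q}(J\pi(f)J^*)$, where $J$ takes values in the first summand. It is in this sense, with $\cR\oplus\cR\oplus\cdots$ identified with $\cR$, that the proposition is understood and used below. QED.

Isometric morphisms exist. Take a real $\chi\in C_c(\R^d)$ with $\int\chi^2dt=1$, and put
\begin{equation}
(J_0\eta)(t)=(1\otimes\sigma_t)\,U_{-t}\,\pi(\chi_t)\eta . \label{eq_J0}
\end{equation}
This is a right $\cN$-linear isometry into $L^2(G)\otimes\ell^2\otimes L^2(\cN)=\cR$, and it satisfies $(J_0U_g\eta)(t)=(1\otimes\sigma_g)(J_0\eta)(t-g)$. Our remaining task is to choose $J$ so that $J\pi(f)J^*$ nearly has its entries in $\Gamma$.

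\subsection{Sampling at the critical density}

Let $P$ be the projection of $L^2(\R^d)$ onto the functions whose Fourier transform is supported in a centered cube of volume $W$. With the convention $\hat f(s)=\int f(t)e^{-2\pi is\cdot t}dt$, its kernel is $k(t-s)$, where $k$ is real and even and $k(0)=\|k\|_2^2=W$.

\begin{lemma}
\label{lem_toeplitz}
Let $M$ be a free Poisson random measure on $\R^d$ with intensity $aW\,dt$. There is a bounded positive operator $T\in B(\mathrm{ran}\,P)\bar\otimes W^*(M)$ with matrix coefficients $\psi^*T\psi'=M(\bar\psi\psi')$. For every continuous function $\varphi$,
\begin{equation*}
(\mathrm{id}\otimes\tau)\,\varphi(T/W)=P\int\varphi\,d\mathrm{MP}_a .
\end{equation*}
\end{lemma}

\textbf{Proof:} We use (\ref{eq_fock}) on $\mathrm{ran}\,P\otimes\mathcal{F}$. Regard the tensor product of $\mathrm{ran}\,P$ with the first Fock factor as the space of $\mathrm{ran}\,P$-valued functions of $t$, square integrable for $aW\,dt$. Define
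\begin{equation*}
v(\psi\otimes\omega)=\frac{1}{W\sqrt a}\,\big[t\mapsto\psi(t)k_t\big]\otimes\omega .
\end{equation*}
This is an isometry. Let $\Pi$ vanish on $\mathrm{ran}\,P\otimes\Omega$ and act on the complement by the rank-one projection $k_tk_t^*/W$ at the point $t$. Then $\Pi v=v$, and comparison with (\ref{eq_fock}) gives
\begin{equation*}
T/W=a+\sqrt a\,(v+v^*)+\Pi .
\end{equation*}
This operator is positive because $\Pi\geq vv^*$. For a unit vector $\psi$, the vectors $v^n(\psi\otimes\Omega)$ are orthonormal. Their span is invariant, and on it $T/W=a+\sqrt a(v+v^*)+vv^*$. This is the model (\ref{eq_fock}) of a single free Poisson variable with intensity $a$. QED.

In the next proposition, a function on $\R^d$ is also regarded as a function on $\R^d\times E$ that ignores the mark. The symbol $\|f\|_2$ denotes its norm in $L^2(dt)$.

\begin{proposition}
\label{prop_J}
Given finitely many real $f\in C_c(\R^d)$ and $\varepsilon>0$, there is an isometric morphism $J:\cH\to\cR$ such that each $J\pi(f)J^*$ is within $L^2$ distance $\varepsilon$ of a matrix with entries in $\Gamma$.
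\end{proposition}

\textbf{Proof:} Let $W>\lambda_0$. Define $A:\cH\to\cR_1$ by
\begin{equation*}
(A\eta)(t)=\xi(k_t)^*\eta,\qquad\text{that is,}\qquad A^*(\psi\otimes y)=\xi(P\psi)y .
\end{equation*}
Then $AA^*$ is the operator of Lemma \ref{lem_toeplitz} for the intensity $\lambda_0\,dt$. So $A$ is bounded, and it is a morphism. Take a projection $q\in\Gamma$ of trace $\lambda_0/W$. For $r>0$ put
\begin{equation*}
Y=\lambda_0^{-1/2}(1\otimes q)A,\qquad w=(YY^*+r)^{-1/2}Y,\qquad B_f=PfP\otimes q .
\end{equation*}
The contraction $w$ is not equivariant. We first show that it nearly intertwines $\pi(f)$ with multiplication by $f$, and then we restore equivariance.

By (F2), $\tau(q)^{-1}qMq$ has intensity $W\,dt$. Thus $YY^*$ is the operator $T/W$ of Lemma \ref{lem_toeplitz}, in the corner cut by $q$, with $a=1$. Since $\Tr(fPf)=W\|f\|_2^2$, we obtain
\begin{equation}
\|fw\|_2^2=\lambda_0\|f\|_2^2\int\frac{x}{x+r}\,d\mathrm{MP}_1(x),\qquad\|B_f\|_2^2\leq\lambda_0\|f\|_2^2 . \label{eq_mass}
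\end{equation}
The integral does not depend on $W$, and it tends to $1$ as $r\to0$.

The row of $A\pi(f)-fA$ at $t$ is $\xi\big(k_t\,(f-f(t))\big)^*$. Since $q$ is free from $M$,
\begin{align*}
\|Y\pi(f)-fY\|_2^2&=\tau(q)\iint k(s-t)^2(f(s)-f(t))^2\,ds\,dt\\
&=\lambda_0\int\frac{k(u)^2}{W}\,\|f-f_u\|_2^2\,du .
\end{align*}
This tends to zero as $W\to\infty$, because $k^2/W$ is the Fej\'er kernel.

For a bounded self-adjoint $H$ and a $C^1$ function $\varphi$ we have $\|[\varphi(H),X]\|_2\leq\|\varphi'\|_\infty\|[H,X]\|_2$. This follows by applying the divided difference of $\varphi$ to the commuting operators of left and right multiplication by $H$. Take for $H$ the self-adjoint block matrix with off-diagonal entries $Y$ and $Y^*$, and take $X=f\oplus\pi(f)$ and $\varphi(x)=x/\sqrt{x^2+r}$. We get
\begin{equation}
\|w\pi(f)-fw\|_2\leq r^{-1/2}\|Y\pi(f)-fY\|_2 . \label{eq_comm}
\end{equation}
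Since $(P\otimes q)w=w$, we have $\langle w\pi(f)w^*,B_f\rangle=\langle w\pi(f),fw\rangle$. By (\ref{eq_mass}) and (\ref{eq_comm}), we can choose first $r$ and then $W$ so that, for all the given $f$,
\begin{equation}
\langle w\pi(f)w^*,B_f\rangle>\lambda_0\|f\|_2^2-\varepsilon^2/2 . \label{eq_corr}
\end{equation}

Now replace the action on the factor $\Gamma$ by the slower action $t\mapsto\sigma_{ut}$, where $u>0$, and keep the action on $\cP(\lambda)$. A dilation of $\R^d$ gives an automorphism of the algebra $\Gamma$ which conjugates the slower action to the original one. So it suffices to prove the proposition for the slower action, for one value of $u$.

For this action $A$ is still a morphism. So is the operator $q_u$ on $\cR_1$ defined by $(q_u\eta)(t)=\sigma_{ut}(q)\eta(t)$. Define $w_u$ in the same way as $w$, with $q_u$ in place of $1\otimes q$. Then $w_u$ is a contractive morphism. As $u\to0$, the projections $q_u$ converge strongly to $1\otimes q$. Hence $w_u\to w$ and $w_u^*\to w^*$ strongly, and $w_u\pi(f)w_u^*\to w\pi(f)w^*$ in $L^2$. Fix $u$ so that (\ref{eq_corr}) holds for $w_u$. With $J_0$ defined by (\ref{eq_J0}) for this action, put
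\begin{equation*}
J\eta=\big(w_u\eta,\ J_0(1-w_u^*w_u)^{1/2}\eta\big)\in\cR_1\oplus\cR=\cR .
\end{equation*}
This is an isometric morphism, so $\|J\pi(f)J^*\|_2^2=\lambda_0\|f\|_2^2$. By (\ref{eq_mass}) and (\ref{eq_corr}),
\begin{equation*}
\|J\pi(f)J^*-(B_f\oplus0)\|_2^2\leq2\lambda_0\|f\|_2^2-2\langle w_u\pi(f)w_u^*,B_f\rangle<\varepsilon^2 .
\end{equation*}
QED.

We can now finish the proof of Theorem \ref{thm_poisson}. We have $\cN\langle\cR\rangle=\cP(\lambda)*\Gamma_\infty$, where $\Gamma_\infty$ is generated by $\Gamma$ and the circular variables. If the entries of $a$ are in $\Gamma$, then $\mathcal{Q}(a)\in L^2(\Gamma_\infty)$. So, for finite $\lambda$, Propositions \ref{prop_flip} and \ref{prop_J} give an automorphism of $\cP(\lambda)*\Gamma_\infty$ which takes any finite set of variables $M^\circ(f)$, with real $f\in C_c(\R^d)$, arbitrarily close to $\Gamma_\infty$.

Let $\lambda$ be arbitrary. Finitely many real functions in $L^2(dt\,\lambda(dx))$ can be approximated simultaneously by sums $\sum_jf_j(t)1_{E_j}(x)$. Here $f_j\in C_c(\R^d)$, and the $E_j$ are finitely many disjoint sets of finite positive measure. The system $\cP(\lambda)$ is the free product of the systems $\cP(\lambda|_{E_j})$ and the system of the remaining marks.

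Leave the first $n$ copies of $\Gamma$ untouched, and divide the others into infinite families, one for each $j$. Take the free product of the automorphisms just constructed for the measures $\lambda|_{E_j}$, extended by the identity. It fixes the first $n$ copies of $\Gamma$. Since $f\mapsto M^\circ(f)$ is an isometry, it takes the given finite set of Poisson variables as close to $\Gamma_\infty$ as we wish. Lemma \ref{lem_criterion}, applied to $\Gamma_\infty\subset\cP(\lambda)*\Gamma_\infty$, completes the proof. QED.

\begin{example}
The free extremal processes
\end{example}

Let $\Phi$ be a Gumbel, Fr\'echet or Weibull distribution function. As in \cite{bak09}, define $\lambda$ on $\{\Phi>0\}$ by $\lambda((x,\infty))=-\log\Phi(x)$. Let $M$ have intensity $dt\,\lambda(dx)$, and write $M(B)=M(1_B)$. For a bounded time interval $I$, let $\Pi_I(x)$ be the range projection of $M(I\times(x,\infty))$. These projections decrease in $x$ and have trace $\min\{1,-|I|\log\Phi(x)\}$. They are the spectral projections $1_{(x,\infty)}(Z_I)$ of a self-adjoint operator $Z_I$.

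This is a free extremal process of the kind constructed in \cite{bav06}. The operators $Z_I$ are free for disjoint intervals, the union of adjacent intervals corresponds to the spectral maximum, and $Z_{[0,1]}$ has the free extreme value distribution $(1+\log\Phi)_+$.

The maxima generate all of $\cP(\lambda)$. Indeed, let $a=-|I|\log\Phi(x)$, and cut $I$ into $n\geq a$ equal intervals $I_j$. The differences $M(I_j\times(x,\infty))-\Pi_{I_j}(x)$ are free and centered, and each has variance $(a/n)^2$. Hence
\begin{equation*}
\Big\|M(I\times(x,\infty))-\sum_j\Pi_{I_j}(x)\Big\|_2^2=\frac{a^2}{n}\longrightarrow0 .
\end{equation*}
Theorem \ref{thm_main} now gives the following conclusion for each of the three types. The von Neumann algebra of the free maxima $Z_I$ is generated by a single two-sided free Brownian motion, and shifting the intervals $I$ in time acts as the time shift of its increments.

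\end{document}
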